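\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\RP}{\mathbb{RP}}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\inc}{inc}
\DeclareMathOperator{\ov}{ov}
\DeclareMathOperator{\new}{new}
\DeclareMathOperator{\nul}{null}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{On the Sharp Threshold for Embeddability\\ of Random Simplicial Complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

The random graph $G(n,p)$ stops being planar at $p=1/n$, and beyond this point it embeds in no fixed compact surface. The corresponding question for the random $k$-complex $X^k(n,p)$ is whether it embeds in $\R^{2k}$. Wagner showed that the threshold for this property has order $1/n$.

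We determine the sharp threshold for every $k\geq 2$. It is $c_k/n$, where $c_k$ is the Linial--Peled constant ($c_2\approx 2.754$), and it is the same for $\R^{2k}$ and for every compact $2k$-manifold. Non-embeddability follows from a stronger fact: for $p=O(1/n)$, every embeddable subcomplex of $X^k(n,p)$ has top Betti number $o(n^k)$.

\section{Introduction}

For random graphs, planarity is well understood. If $c<1$, then \emph{asymptotically almost surely (a.a.s.)}, that is, with probability $1-o(1)$ as $n\to\infty$, each component of $G(n,c/n)$ has at most one cycle \cite{ER}, so the graph is planar. If $c>1$, it a.a.s.\ contains a subdivision of every fixed complete graph, by a theorem of Ajtai, Koml\'os and Szemer\'edi \cite{AKS}. Thus $1/n$ is a \emph{sharp threshold} for embeddability in any given compact surface: for each $\epsilon>0$, the probability of embedding drops from $1-o(1)$ to $o(1)$ between $1-\epsilon$ and $1+\epsilon$ times this value.

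The random complex $X^k(n,p)$ of Linial, Meshulam and Wallach \cite{LM,MW} has vertex set $[n]$, all faces of dimension less than $k$, and each $k$-face independently with probability $p$. Every $k$-complex embeds in $\R^{2k+1}$, so the counterpart of planarity is embeddability in $\R^{2k}$.

Here subdivisions of large complete complexes no longer locate the threshold. Gundert and Wagner \cite{GW} proved that in $X^2(n,p)$ they appear only at $p=\Theta(1/\sqrt n)$, whereas Wagner \cite{Wagner} had shown, using the weaker notion of a \emph{homological minor}, that embeddability of $X^k(n,p)$ in $\R^{2k}$ is lost at $p=\Theta(1/n)$. For piecewise linear (PL) embeddings, Adiprasito's theorem \cite{Adiprasito} that an embeddable complex has at most $k+2$ times as many $k$-faces as $(k-1)$-faces gives the explicit upper bound $(k+1)(k+2)/n$. To our knowledge, a sharp threshold was not known for any $k\geq2$.

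We find this threshold in all dimensions. Let
\[
h(\lambda)=\frac{1}{1-e^{-\lambda}}-\frac1\lambda\qquad(\lambda>0),
\]
let $\lambda_k$ be the unique solution of $h(\lambda_k)=k/(k+1)$, and put
\[
c_k=\frac{\lambda_k}{(1-e^{-\lambda_k})^k}.
\]
Then $c_2\approx2.754$, $c_3\approx 3.907$, and $c_k=k+1-o(1)$ for large $k$. Aronshtam and Linial \cite{AL} and Linial and Peled \cite{LP} identified $c_k/n$ as the point where $X^k(n,p)$ acquires large $k$-cycles with real coefficients.

\begin{theorem}\label{thm:main}
Let $k\geq2$, and let $M$ be $\R^{2k}$ or any compact $2k$-manifold. For every constant $c>0$,
\[
\Pr\big[X^k(n,c/n)\text{ embeds in }M\big]\xrightarrow[n\to\infty]{}
\begin{cases}1&\text{if }c<c_k,\\0&\text{if }c>c_k.\end{cases}
\]
\end{theorem}

The upper bound on the threshold comes from a statement that holds for all $c$. An \emph{almost embedding} of a complex is a continuous map under which any two disjoint faces have disjoint images. We write $\beta_k$ for the $k$-th Betti number.

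\begin{theorem}\label{thm:upper}
Fix $k\geq2$, $c,\epsilon>0$ and $b\geq0$. A.a.s., no subcomplex $Y$ of $X^k(n,c/n)$ with $\beta_k(Y;\F_2)\geq\epsilon n^k$ has an almost embedding in any $2k$-manifold $M$ with $\beta_k(M;\F_2)\leq b$.
\end{theorem}

For graphs embedded in a surface, the analogous statement follows from Euler's formula and the scarcity of short cycles. Our proof is of a different kind. We take a small non-embeddable complex whose $k$-faces are missing from $Y$ but can be filled by chains of $Y$. In a homological minor, the fillings of disjoint faces would have to be disjoint. We let them overlap, and we cancel the overlaps by adding tensor products of cycles. There is room for this because the tensor square of the cycle space has dimension of order $n^{2k}$, while only $O(n^{2k-1})$ pairs of faces share a vertex.

The lower bound on the threshold reads as follows.

\begin{theorem}\label{thm:lower}
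For $k\geq2$ and $c<c_k$, the complex $X^k(n,c/n)$ a.a.s.\ embeds in $\R^{2k}$. For $k\geq3$ the embedding can be chosen PL.
\end{theorem}

The embedding is obtained by thickening the complex to a manifold and applying the $h$-cobordism theorem or, for $k=2$, Freedman's theorems \cite{Freedman}. This use of Freedman's work is known for acyclic $2$-complexes; see Kranjc \cite{Kranjc}. It requires control of the \emph{integral} homology of $X^k(n,c/n)$ for all $c<c_k$. The spectral method of \cite{LP} gives this only over $\R$, so we include a proof of the integral statement.

\section{Preliminaries}

\paragraph{Complexes and Cycles.}
Throughout, $k\geq2$ is fixed, complexes are finite, and logarithms are natural. Manifolds are nonempty topological manifolds, possibly with boundary. We do not distinguish between a complex and its polyhedron.

A \emph{facet} is a $(k+1)$-subset of $[n]$ and a \emph{ridge} is a $k$-subset. We let $N=\binom n{k+1}$. A set $Y$ of facets is identified with the complex it generates, and $Y+\sigma$ and $Y-\sigma$ denote the result of adding or removing a facet. For a $k$-complex $Y$ and a field $\F$, we write $C_k(Y;\F)$ for the space of $k$-chains and $Z_k(Y;\F)=H_k(Y;\F)$ for the space of $k$-cycles. A chain \emph{contains} the facets that have a nonzero coefficient in it. The \emph{shadow} of $Y$ is
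\[
\Sh(Y;\F)=\{\sigma\notin Y:\ \sigma\text{ is a facet and }\partial\sigma\in\partial C_k(Y;\F)\}.
\]

\paragraph{The Constant $c_k$.}
The following elementary lemma also shows that $\lambda_k$ is well defined.

\begin{lemma}\label{lem:constant}
The function $h$ increases strictly from $1/2$ to $1$. If $0<c<c_k$, then the sequence given by $\mu_0=c$ and $\mu_{t+1}=c(1-e^{-\mu_t})^k$ satisfies $h(\mu_t)<k/(k+1)$ for all large $t$.
\end{lemma}

\begin{proof}
The limits of $h$ at $0$ and $\infty$ are $1/2$ and $1$. From $\lambda<2\sinh(\lambda/2)$ we get $\lambda^2e^\lambda<(e^\lambda-1)^2$, which says that $h'(\lambda)>0$. The same inequality can be rewritten as
\[
\frac{h(\lambda)}{1-h(\lambda)}=\frac{\lambda e^\lambda-e^\lambda+1}{e^\lambda-1-\lambda}<\frac{e^\lambda-1}{\lambda}.
\]
Hence $k\lambda<e^\lambda-1$ for $\lambda\geq\lambda_k$, and so $\lambda/(1-e^{-\lambda})^k$ is increasing on $[\lambda_k,\infty)$. The sequence $\mu_t$ decreases to a solution of $\mu=c(1-e^{-\mu})^k$. If $\mu\geq\lambda_k$, it would follow that $c\geq c_k$.
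\end{proof}

\paragraph{Cycles in Random Complexes.}
We use two known results on $X^k(n,c/n)$.

\begin{theorem}[Linial and Peled \cite{LP}; see also \cite{AL}]\label{thm:LP}
For every $c>c_k$ there is $\epsilon>0$ such that a.a.s.\ $\beta_k(X^k(n,c/n);\R)\geq\epsilon n^k$.
\end{theorem}

Betti numbers over $\F_2$ are at least as large as those over $\R$, and every $2k$-manifold contains a copy of $\R^{2k}$. So Theorem~\ref{thm:main} follows from Theorems~\ref{thm:upper}, \ref{thm:lower} and~\ref{thm:LP}.

A \emph{core} is a nonempty set of facets such that no ridge lies in exactly one of them. The facets contained in a nonzero cycle, over any field, form a core.

\begin{theorem}[Aronshtam, Linial, {\L}uczak and Meshulam \cite{ALLM}]\label{thm:cores}
For every $c>0$ there is $\delta>0$ such that a.a.s.\ every core in $X^k(n,c/n)$ with at most $\delta n^k$ facets contains the boundary of a $(k+1)$-simplex.
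\end{theorem}

\paragraph{The Van Kampen Obstruction.}
In this paragraph coefficients are in $\F_2$. For a space $A$, let $\Gamma A$ be the quotient of $S^\infty\times A\times A$ by the involution $(s,x,y)\mapsto(-s,y,x)$. Give $S^\infty$ the usual cell structure, with a cell $e_i$ and its antipode in each dimension $i$, and let $W$ be its chain complex. For a chain complex $C$, let $\Gamma C$ be the corresponding quotient of $W\otimes C\otimes C$. If $Y$ is a simplicial complex, then $\Gamma C_*(Y)$ is the cellular chain complex of $\Gamma Y$.

We need two standard facts from the construction of Steenrod operations \cite{May}. First, if $S_*(A)$ is the singular chain complex, then $H_*(\Gamma S_*(A))\cong H_*(\Gamma A)$, naturally in $A$ and compatibly with the cellular description. Second, chain homotopic maps $C\to C'$ induce the same map $H_*(\Gamma C)\to H_*(\Gamma C')$.

The \emph{van Kampen complex} $K$ has $k+1$ classes of three vertices each, and its faces are the sets with at most one vertex in each class. Its reduced homology vanishes outside dimension $k$. Its van Kampen obstruction modulo $2$ is nonzero (\cite{vK}; see also \cite{Melikhov}), which means the following.

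\begin{theorem}[Van Kampen]\label{thm:vK}
There is a $2k$-cycle $\xi\in\Gamma C_*(K)$ which is a sum of cells $e_i\otimes\sigma\otimes\tau$ with $\sigma\cap\tau=\emptyset$, and whose image in $H_{2k}(\Gamma(\mathrm{point}))=H_{2k}(\RP^\infty)$ is the generator $[\RP^{2k}]$.
\end{theorem}

\section{The Upper Bound for Embeddability}

In this section we prove Theorem~\ref{thm:upper}. All coefficients are in $\F_2$. We show that embeddable complexes with many cycles are so rare that a first moment bound excludes them.

\paragraph{Basic Set-Up.}
Fix a set $T$ of facets with $Z_k(T)=0$. For $\sigma\in\Sh(T)$, let $z_\sigma$ be the unique nonzero cycle of $T+\sigma$. For $R\subseteq\Sh(T)$, the cycles $z_\sigma$ with $\sigma\in R$ form a basis of $Z_k(T\cup R)$. Let
\[
Z(R)=\{z\in Z_k(T\cup R):\ z\text{ contains an even number of facets of }R\}.
\]
This space is spanned by the sums $z_\sigma+z_\tau$ with $\sigma,\tau\in R$. We call $R$ \emph{realizable} if $T\cup R$ has an almost embedding $f$ in some $2k$-manifold $M$ such that $f_*\colon Z_k(T\cup R)\to H_k(M)$ vanishes on $Z(R)$. Subsets of realizable sets are realizable.

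Define a linear map $\pi$ on tensor products of $k$-chains by
\[
\pi(\sigma\otimes\tau)=\begin{cases}\sigma\otimes\tau&\text{if }\sigma\cap\tau\neq\emptyset,\\0&\text{otherwise,}\end{cases}
\qquad\text{and let}\qquad L(R)=\pi\big(Z(R)\otimes Z(R)\big).
\]
So $\pi$ records the overlap of two chains, and $L(R)$ consists of the overlaps that can be cancelled using $Z(R)$. The space $L(R)$ grows with $R$ and is invariant under exchanging the two factors.

\paragraph{The Main Idea.}
The next lemma takes the place of a forbidden minor. The last part of its proof adapts the argument behind Volovikov's van Kampen--Flores theorem for manifolds \cite{Volovikov}. Chain maps were used to prove non-embeddability in \cite{Wagner,GPPTW}.

\begin{lemma}\label{lem:obstruction}
Let $R\subseteq\Sh(T)$, and let $K$ be a copy of the van Kampen complex with all facets in $\Sh(T)\setminus R$. Suppose that for each facet $\tau$ of $K$ there is a cycle $y_\tau\in Z(R+\tau)$ containing $\tau$, such that
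\begin{enumerate}
\item[(i)] no facet of $y_\tau$ uses a vertex of $K$ outside $\tau$;
\item[(ii)] $\pi(y_\sigma\otimes y_\tau)\in L(R)$ for all disjoint facets $\sigma,\tau$ of $K$.
\end{enumerate}
Then $R$ is not realizable.
\end{lemma}

\begin{proof}
Let $Y=T\cup R$. It contains the $(k-1)$-skeleton of $K$, since the facets of $K$ lie in $\Sh(T)$. Extend this inclusion to a chain map $\varphi\colon C_*(K)\to C_*(Y)$ by setting $\varphi(\tau)=y_\tau+\tau$ for facets $\tau$.

Each $\varphi(\tau)$ contains an odd number of facets of $R$. Each $k$-cycle of $K$ has an even number of facets, as one sees by grouping them according to their ridge that misses the first vertex class. Therefore
\begin{equation}\label{eq:cyclesK}
\varphi(Z_k(K))\subseteq Z(R).
\end{equation}

Apply $\Gamma\varphi$ to a cell $e_i\otimes\sigma\otimes\tau$ of the cycle $\xi$ from Theorem~\ref{thm:vK}. If $\sigma$ or $\tau$ has dimension less than $k$, then by (i) the tensor $\varphi(\sigma)\otimes\varphi(\tau)$ involves only pairs of disjoint faces. Otherwise $i=0$, and (i) and (ii) give
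\[
\pi(\varphi(\sigma)\otimes\varphi(\tau))=\pi(y_\sigma\otimes y_\tau)\in\pi(Z(R)\otimes Z(R)).
\]
Summing over the cells of $\xi$, we find $w\in Z(R)\otimes Z(R)$ such that
\[
\xi'=\Gamma\varphi(\xi)+e_0\otimes w
\]
involves only pairs of disjoint faces of $Y$. Both summands are cycles.

Now suppose that $f\colon Y\to M$ is an almost embedding with $f_*Z(R)=0$. After adding an open collar, we may assume that $M$ has no boundary. The class of $e_0\otimes w$ maps to zero in $H_{2k}(\Gamma M)$, because $w$ maps to zero in $H_{2k}(M\times M)$. By \eqref{eq:cyclesK}, the chain map $f_\#\varphi\colon C_*(K)\to S_*(M)$ induces the same map in homology as a constant map to some point $x\in M$. Over a field, this implies that the two are chain homotopic. Hence $(\Gamma f)_*[\xi']$ is the class of $\RP^{2k}\times\{(x,x)\}$.

Replacing $S^\infty$ by $S^{2k+1}$ does not change $H_{2k}(\Gamma M)$, and it turns $\Gamma M$ into a manifold. The points $[s,y,y]$ form a properly embedded submanifold $\Delta$ of codimension $2k$. Since $f$ is an almost embedding, the image of $\xi'$ avoids $\Delta$, so its intersection number with $\Delta$ is $0$. On the other hand, in a chart around $x$, the class of $\RP^{2k}\times\{(x,x)\}$ is represented by
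\[
[s]\longmapsto[s,\,x+\bar s,\,x-\bar s],
\]
where $\bar s\in\R^{2k}$ is obtained from $s\in S^{2k}$ by dropping the last coordinate. This map meets $\Delta$ exactly once, and transversally. So the intersection number is $1$, a contradiction.
\end{proof}

\paragraph{The Growth of $L(R)$.}
To find the cycles $y_\tau$, we study how $L(R)$ changes when one or two facets are added. For $R\subseteq\Sh(T)$ and $\sigma,\tau\in\Sh(T)$, consider the nonnegative integers
\begin{align*}
\inc(R;\sigma)&=\dim L(R+\sigma)-\dim L(R),\\
\ov(R;\sigma,\tau)&=\dim\big(L(R+\sigma)\cap L(R+\tau)\big)-\dim L(R),\\
\new(R;\sigma,\tau)&=\dim L(R+\sigma+\tau)-\dim\big(L(R+\sigma)+L(R+\tau)\big).
\end{align*}
The dimension formula for a sum of subspaces gives
\begin{equation}\label{eq:second}
\inc(R+\tau;\sigma)-\inc(R;\sigma)=\new(R;\sigma,\tau)-\ov(R;\sigma,\tau).
\end{equation}

Let $O\subseteq\Sh(T)$. A cycle $y\in Z(R)$ is \emph{good} for $(R,O)$ if, for every $\sigma\in O$, no facet of $y$ meets $\sigma$ and
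\[
\pi\big(Z(R+\sigma)\otimes y\big)\subseteq L(R).
\]
A facet of $R$ is \emph{blocked} for $(R,O)$ if no good cycle contains it.

\begin{lemma}\label{lem:growth}
Let $R\subseteq\Sh(T)$ be nonempty.
\begin{enumerate}
\item[(a)] $\new(R;\sigma,\tau)\leq2$ for all $\sigma,\tau\in\Sh(T)$.
\item[(b)] $\sum_{\{\sigma,\tau\}\in\binom R2}\new(R-\sigma-\tau;\sigma,\tau)\leq6\dim L(R)$.
\item[(c)] If every vertex lies in at most $d$ facets of $T\cup R$, then the number of facets blocked for $(R,O)$ is at most $1+\sum_{\sigma\in O}\big((k+1)d+\inc(R;\sigma)\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\rho\in R$ and write $x_\sigma=z_\sigma+z_\rho$. Adding $\sigma$ to $R$ adds the single generator $x_\sigma$ to $Z(R)$.

(a) Modulo $L(R+\sigma)+L(R+\tau)$, the space $L(R+\sigma+\tau)$ is spanned by $\pi(x_\sigma\otimes x_\tau)$ and $\pi(x_\tau\otimes x_\sigma)$.

(b) Choose a basis of $L(R)$ consisting of vectors $\pi\big((z_{\rho_1}+z_{\rho_2})\otimes(z_{\rho_3}+z_{\rho_4})\big)$ with $\rho_i\in R$. Such a vector lies in $L(R-\sigma)+L(R-\tau)$ unless both $\sigma$ and $\tau$ occur among the $\rho_i$. So each basis vector contributes to at most six terms of the sum.

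(c) Reading off the coefficients of the facets of $R$ identifies $Z(R)$ with a hyperplane in $\F_2^R$. The requirement that no facet of $y$ meets $\sigma$ consists of at most $(k+1)d$ linear conditions. The other requirement says that $\pi(x_\sigma\otimes y)$ vanishes in $L(R+\sigma)/L(R)$, which amounts to at most $\inc(R;\sigma)$ linear conditions. Thus the good cycles form a subspace of $\F_2^R$ whose codimension is at most the stated bound. A subspace of codimension $r$ vanishes identically on at most $r$ coordinates.
\end{proof}

\paragraph{Counting Realizable Sets.}
Given a constant $D$, call $R\subseteq\Sh(T)$ \emph{admissible} if it is realizable and every vertex lies in at most $Dn^{k-1}$ facets of $T\cup R$. Counting the pairs of facets with a common vertex, we see that an admissible set satisfies
\begin{equation}\label{eq:A}
\dim L(R)\leq A:=D^2n^{2k-1}.
\end{equation}

The next proof uses basic properties of the Shannon entropy $H$ \cite{CT}. In particular, it uses the familiar device of making exchangeable variables nearly independent by conditioning on some of them; see, e.g., \cite{RT}.

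\begin{proposition}\label{prop:count}
Fix $D,\eta,\Lambda>0$ and let $m=\lceil\eta n^k\rceil$. For all large $n$ and every $T$ with $Z_k(T)=0$, there are fewer than $e^{-\Lambda m}N^m/m!$ admissible sets of size $m$.
\end{proposition}

\begin{proof}
All estimates below are uniform in $T$. Suppose that the bound fails. Let $(\tau_1,\dots,\tau_m)$ be a uniformly random admissible $m$-set in uniformly random order, and let $R_j=\{\tau_1,\dots,\tau_j\}$. The sequence is exchangeable and has entropy at least $m\log N-\Lambda m$. We show that, with positive probability, some $R_j$ satisfies the hypotheses of Lemma~\ref{lem:obstruction}. This is a contradiction, because $R_j$ is always realizable.

\medskip\noindent\emph{Step 1: choice of $j$.}
Put $d_j=\log N-H(\tau_{j+1}\mid\tau_1,\dots,\tau_j)\geq0$. By exchangeability, $d_{j+1}-d_j$ is the mutual information of $\tau_{j+1}$ and $\tau_{j+2}$ given $\tau_1,\dots,\tau_j$, so it is nonnegative. Since $\sum_{j<m}d_j\leq\Lambda m$, we get $d_j\leq2\Lambda$ for $j\leq m/2$. Put
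\[
a_j=\E\inc(R_j;\tau_{j+1}),\qquad b_j=\E\ov(R_j;\tau_{j+1},\tau_{j+2}),\qquad g_j=\E\new(R_j;\tau_{j+1},\tau_{j+2}).
\]
Using exchangeability, we obtain from \eqref{eq:A}, \eqref{eq:second} and Lemma~\ref{lem:growth}(b) that
\[
\sum_{j<m}a_j\leq A,\qquad a_{j+1}-a_j=g_j-b_j,\qquad g_j\leq\frac{6A}{\binom{j+2}2}\leq\frac{12A}{j^2}.
\]
Let $s=\lfloor m/8\rfloor$, and choose $i$ with $s\leq i<2s$ and $a_i\leq A/s$. Summing over $i\leq j<i+s$ gives
\[
\sum_j a_j\leq A,\qquad \sum_j b_j\leq a_i+\sum_jg_j\leq\frac{13A}{s},\qquad \sum_j(d_{j+1}-d_j)\leq2\Lambda.
\]
For some $j$ in this range, each of the three summands is at most four times its average. Fix this $j$. Then
\begin{equation}\label{eq:j}
j=\Theta(n^k),\qquad a_j=O(n^{k-1}),\qquad b_j=O(1/n),\qquad d_{j+1}-d_j=O(n^{-k}).
\end{equation}

Write $R=R_j$, and let $\nu$ be the conditional distribution of $\tau_{j+1}$ given $\tau_1,\dots,\tau_j$. By Pinsker's inequality and \eqref{eq:j}, the conditional distribution of $(\tau_{j+1},\tau_{j+2})$ has expected total variation distance $o(1)$ from $\nu\otimes\nu$. Hence, if $\sigma$ and $\tau$ are drawn independently from $\nu$, Markov's inequality gives
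\begin{equation}\label{eq:typical}
\Pr\big[\ov(R;\sigma,\tau)>0\big]=o(1),\qquad \Pr\big[\inc(R;\sigma)>n^{k-1/2}\big]=o(1).
\end{equation}
Here and below, probabilities include the choice of $\tau_1,\dots,\tau_j$.

\medskip\noindent\emph{Step 2: a random van Kampen complex.}
Let $S=\{\sigma:\nu(\sigma)\geq1/(2N)\}$. Then $S\subseteq\Sh(T)\setminus R$ and $\nu(S)\geq1/2$, so
\[
H(\nu)\leq\log2+\log N-\tfrac12\log(N/|S|).
\]
The nonnegative variable $\log N-H(\nu)$ has mean $d_j\leq2\Lambda$. With probability at least $1/2$ it is at most $4\Lambda$, and then $|S|\geq e^{-8\Lambda}N/4$.

Independently of everything else, choose a uniformly random map $\psi$ from the vertex set of the van Kampen complex $K$ to $[n]$. If a subset of $[n]^{k+1}$ has density $\alpha$, then it contains a random $3\times\dots\times3$ box, with repetitions allowed, with probability at least $\alpha^{3^{k+1}}$. This follows by applying Jensen's inequality once in each coordinate. Since $\psi$ is a.a.s.\ injective, the event
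\[
\mathcal G=\{\psi\text{ is injective and maps every facet of }K\text{ into }S\}
\]
has probability bounded away from zero.

The images under $\psi$ of disjoint facets are independent. Each of them equals a given $\sigma\in S$ with probability at most $1/N\leq2\nu(\sigma)$. By \eqref{eq:typical}, outside an event of probability $o(1)$, the event $\mathcal G$ therefore implies
\begin{equation}\label{eq:goodK}
\ov(R;\psi\sigma,\psi\tau)=0\quad\text{and}\quad\inc(R;\psi\sigma)\leq n^{k-1/2}
\qquad\text{for all disjoint facets }\sigma,\tau\text{ of }K.
\end{equation}

\medskip\noindent\emph{Step 3: no facet is blocked.}
Fix a facet $\tau$ of $K$, and let $O_\tau$ be the set of images of the $2^{k+1}$ facets disjoint from $\tau$. Call $O_\tau$ \emph{light} for a set $R'$ if $O_\tau\subseteq\Sh(T)$ and $\inc(R';\sigma)\leq n^{k-1/2}+2$ for all $\sigma\in O_\tau$.

If $O_\tau$ is light for $R_{j+1}$, then by Lemma~\ref{lem:growth}(c) only $O(n^{k-1/2})$ facets are blocked for $(R_{j+1},O_\tau)$. The facets $\tau_1,\dots,\tau_{j+1}$ are exchangeable and independent of $O_\tau$, so
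\[
\Pr\big[O_\tau\text{ is light for }R+\tau_{j+1}\text{ and }\tau_{j+1}\text{ is blocked for }(R+\tau_{j+1},O_\tau)\big]=O(n^{-1/2}).
\]
Condition on $\tau_1,\dots,\tau_j$ and $O_\tau$. Then $\tau_{j+1}$ has distribution $\nu$, while $\psi\tau$ still takes each value $\sigma\in S$ with probability at most $2\nu(\sigma)$. Hence
\[
\Pr\big[\psi\tau\in S,\ O_\tau\text{ is light for }R+\psi\tau,\text{ and }\psi\tau\text{ is blocked for }(R+\psi\tau,O_\tau)\big]=O(n^{-1/2}).
\]
By \eqref{eq:second} and Lemma~\ref{lem:growth}(a), the event $\mathcal G$ together with \eqref{eq:goodK} implies that $O_\tau$ is light for $R+\psi\tau$. So for large $n$ there is an outcome in which $\mathcal G$ and \eqref{eq:goodK} hold and no $\psi\tau$ is blocked for $(R+\psi\tau,O_\tau)$.

\medskip\noindent\emph{Step 4: conclusion.}
Fix such an outcome and identify $K$ with its image. For each facet $\tau$ of $K$, choose a cycle $y_\tau\in Z(R+\tau)$ that contains $\tau$ and is good for $(R+\tau,O_\tau)$. Every vertex of $K$ outside $\tau$ lies in a member of $O_\tau$, so condition (i) of Lemma~\ref{lem:obstruction} holds.

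Let $\sigma,\tau$ be disjoint facets of $K$. Since $y_\sigma\in Z(R+\tau+\sigma)$ and $y_\tau$ is good, $\pi(y_\sigma\otimes y_\tau)\in L(R+\tau)$. In the same way $\pi(y_\tau\otimes y_\sigma)\in L(R+\sigma)$. Exchanging the factors in the latter and using \eqref{eq:goodK}, we obtain
\[
\pi(y_\sigma\otimes y_\tau)\in L(R+\sigma)\cap L(R+\tau)=L(R).
\]
This is condition (ii).
\end{proof}

\paragraph{Random Complexes.}
It remains to sum over the choices of $T$.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $p=c/n$ and $X=X^k(n,p)$. Put $D=2c$, $\eta=2^{-b}\epsilon$, $\Lambda=3c/\eta$ and $m=\lceil\eta n^k\rceil$. By Chernoff's inequality, a.a.s.\ every vertex lies in at most $Dn^{k-1}$ facets of $X$.

Suppose that this holds, and that $f\colon Y\to M$ is an almost embedding with $Y$ and $M$ as in the theorem. Let $T$ be a maximal set of facets of $Y$ with $Z_k(T)=0$. The other $\beta_k(Y)\geq\epsilon n^k$ facets of $Y$ lie in $\Sh(T)$. Since $|H_k(M)|\leq2^b$, there is a set $R$ of $m$ of them on which $f_*z_\sigma$ is constant. Then $f_*Z(R)=0$, so $R$ is admissible for $T$.

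By Proposition~\ref{prop:count}, the expected number of pairs $(T,R)$ such that $R$ is an admissible $m$-set for $T$ and $T\cup R\subseteq X$ is at most
\[
\sum_Tp^{|T|}\cdot e^{-\Lambda m}\frac{(Np)^m}{m!}\leq(1+p)^Ne^{-\Lambda m}e^{Np}\leq e^{2cn^k-3cn^k}=o(1).\qedhere
\]
\end{proof}

\section{The Lower Bound for Embeddability}

We prove Theorem~\ref{thm:lower} in three stages. We first bound the top Betti number over each field, then pass to integer coefficients, and finally construct the embedding.

\paragraph{Homology over a Field.}
For a finite family $\Pi$ of vectors, let $\nul(\Pi)$ be its size minus its rank, and let $\dep(\Pi)$ be the number of members that lie in the span of the other members.

\begin{lemma}\label{lem:vectors}
Let $V$ be a family of $d+1\geq2$ nonzero vectors, and let $\Pi_q$ contain each of them independently with probability $q\in(0,1)$. Then
\[
\E\nul(\Pi_q)\leq\E\dep(\Pi_q)\cdot\int_0^1\frac{1-(1-qx)^d}{1-(1-q)^d}\,dx.
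\]
If $q\to0$ and $qd\to\lambda>0$, the integral tends to $h(\lambda)$.
\end{lemma}

\begin{proof}
Let $\gamma_v(s)$ be the probability that $v$ lies in the span of $\Pi_s\setminus\{v\}$. Then
\[
\frac{d}{ds}\E\nul(\Pi_s)=\sum_{v\in V}\gamma_v(s)\qquad\text{and}\qquad\E\dep(\Pi_q)=q\sum_{v\in V}\gamma_v(q).
\]
As $v\neq0$, the ratio $\gamma_v(s)/(1-(1-s)^d)$ is the probability of the same event conditioned on $\Pi_s\setminus\{v\}$ being nonempty. This ratio is nondecreasing in $s$. Indeed, the event is increasing, the set is uniform given its size, and a binomial variable conditioned to be positive increases stochastically with $s$. Integrating over $0\leq s\leq q$ gives the inequality. The limit is a direct computation.
\end{proof}

The next proof is an interpolation in the spirit of Aizenman, Sims and Starr \cite{ASS}, whose scheme was applied to the rank of sparse random matrices in \cite{CEGHR}. The case $\F=\R$ of the statement is due to Linial and Peled \cite{LP}, and the branching process is the one used in \cite{ALLM,AL}.

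\begin{proposition}\label{prop:field}
For every field $\F$ and every $c<c_k$, we have $\E\beta_k(X^k(n,c/n);\F)=o(n^k)$.
\end{proposition}

\begin{proof}
Declare each ridge \emph{open} with probability $u$, and \emph{select} each facet with probability $q$, all independently. Call a facet \emph{available} if all its ridges are open. Let $X$ consist of the selected available facets, and let $F(u,q)=\E\beta_k(X;\F)$.

For a ridge $\rho$, let $x_\rho$ be the amount by which $\beta_k(X;\F)$ drops when all facets through $\rho$ are deleted. Let $y_\rho$ be the number of facets through $\rho$ that are contained in some cycle of $X$. Differentiating the product measure gives
\[
u\,\partial_uF=\sum_\rho\E x_\rho,\qquad q\,\partial_qF=\frac1{k+1}\sum_\rho\E y_\rho.
\]
From now on let $q=q(u)=c/(nu^k)$. Then, for any fixed ridge $\rho$,
\begin{equation}\label{eq:derivative}
u\,\frac{d}{du}F(u,q(u))=\binom nk\,\E\Big[x_\rho-\frac k{k+1}\,y_\rho\Big].
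\end{equation}
We claim that for each fixed $u\in(0,1]$ the last expectation is at most $o(1)$. It is always at most $c$, since $x_\rho$ is at most the degree of $\rho$. Given the claim, we can therefore integrate \eqref{eq:derivative} over $[u_0,1]$, for any fixed $u_0>0$, and obtain
\[
F(1,c/n)\leq F(u_0,q(u_0))+o(n^k)\leq Nu_0^{k+1}q(u_0)+o(n^k)\leq cu_0n^k+o(n^k).
\]
As $u_0$ is arbitrary, the proposition follows.

To prove the claim, we may condition on $\rho$ being open. Consider the bipartite incidence graph between ridges and facets of $X$. By Chernoff's inequality, a.a.s.\ every open ridge lies in $(1+o(1))u^kn$ available facets. Moreover, two ridges lie in at most one common facet. A breadth-first exploration thus shows that the ball of any fixed radius around $\rho$ converges in distribution to the corresponding ball in the following random tree: every ridge has a Poisson($c$) number of child facets, and every facet has $k$ child ridges.

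Let $X'$ be $X$ without the facets through $\rho$. Say that every facet is \emph{$0$-alive} at each of its ridges. A facet $\sigma$ is \emph{$(t+1)$-alive} at a ridge if each of its other $k$ ridges lies in a facet of $X'-\sigma$ that is $t$-alive there. Using Lemma~\ref{lem:constant}, fix $t$ with $h(\mu_t)<k/(k+1)$. Let $V$ be the set of available facets through $\rho$ that are $t$-alive at $\rho$, and let $\Pi=V\cap X$.

By the local convergence and induction on the levels of the tree, $|\Pi|$ converges in distribution to Poisson($\mu_t$). The set $V$ is determined by $X'$ and the open ridges. Given these, $\Pi$ contains each member of $V$ independently with probability $q$. Since $q|V|\leq c/u^k$, for $0\leq x\leq1$ we get
\[
\E e^{-xq|V|}=\E(1-x)^{|\Pi|}+o(1)=e^{-x\mu_t}+o(1).
\]
The cases $x=1/2$ and $x=1$ show that the variance of $e^{-q|V|/2}$ tends to zero. Hence $q|V|\to\mu_t$ in probability.

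Regard each $\sigma\in V$ as the vector $\partial\sigma$ modulo $\partial C_k(X';\F)$. These vectors are nonzero, since no facet of $X'$ passes through $\rho$. Suppose that the ball of radius $2t+2$ around $\rho$ is a tree, which holds a.a.s. The facets of a nonzero cycle form a core, so every facet through $\rho$ that is contained in a cycle belongs to $\Pi$. Therefore $x_\rho=\nul(\Pi)$ and $y_\rho=\dep(\Pi)$. All four quantities are bounded by the degree of $\rho$, which has bounded second moment. Thus
\[
\E\Big[x_\rho-\frac k{k+1}y_\rho\Big]=\E\Big[\nul(\Pi)-\frac k{k+1}\dep(\Pi)\Big]+o(1).
\]
By Lemma~\ref{lem:vectors} and the choice of $t$, the conditional expectation of the bracket on the right, given $X'$ and the open ridges, is a.a.s.\ nonpositive. It never exceeds $q|V|=O(1)$. This proves the claim.
\end{proof}

\paragraph{Homology over the Integers.}
For a $k$-complex $X$, let $X^+$ be obtained by adding every $(k+1)$-simplex whose boundary lies in $X$.

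\begin{proposition}\label{prop:integers}
Let $c<c_k$ and $X=X^k(n,c/n)$. A.a.s., the $(k+1)$-simplices of $X^+$ are pairwise disjoint, $H_k(X^+;\Z)=0$, and $H_{k-1}(X^+;\Z)$ is free.
\end{proposition}

\begin{proof}
Let $U=\bigcup_\ell\Sh(X;\F_\ell)$, where $\ell$ runs over all primes. We first show that
\begin{equation}\label{eq:U}
\E|U|=o(n^{k+1}).
\end{equation}
Fix $\epsilon>0$ with $c+\epsilon<c_k$, and let $R$ contain each facet outside $X$ independently with probability $\epsilon/n$. Then $\E|R\cap U|=\epsilon\,\E|U|/n$. The complex $X\cup R$ can be coupled to lie in $X^k(n,(c+\epsilon)/n)$, so Proposition~\ref{prop:field} applies to it. In particular, for each fixed prime $\ell$,
\[
\E|R\cap\Sh(X;\F_\ell)|\leq\E\beta_k(X\cup R;\F_\ell)=o(n^k).
\]

To handle large primes, choose a maximal $R'\subseteq R$ whose boundaries are linearly independent modulo $\partial C_k(X;\Q)$. Then $\E|R\setminus R'|\leq\E\beta_k(X\cup R;\Q)=o(n^k)$. Let $r\leq\binom nk$ be the rational rank of the boundary matrix of $X\cup R'$, and put $s_\ell=|R'\cap\Sh(X;\F_\ell)|$. Modulo $\ell$, this matrix has rank at most $r-s_\ell$. So a nonzero $r\times r$ minor is divisible by $\prod_\ell\ell^{s_\ell}$. By Hadamard's inequality, its absolute value is at most $(k+1)^{r/2}$. Treating the primes below and above a fixed number $\ell_0$ separately, we get
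\[
\E|R\cap U|\leq o(n^k)+\E\sum_{\ell>\ell_0}s_\ell\leq o(n^k)+\frac{n^k\log(k+1)}{2\log\ell_0}.
\]
As $\ell_0$ is arbitrary, \eqref{eq:U} follows.

A facet $\sigma\in X$ is contained in a cycle over $\F_\ell$ exactly when $\sigma\in\Sh(X-\sigma;\F_\ell)$. With $p=c/n$, the expected number of facets of $X$ for which this happens for some $\ell$ is thus $\frac p{1-p}\E|U|=o(n^k)$. So a.a.s.\ every cycle of $X$, over every $\F_\ell$, has at most $\delta n^k$ facets, with $\delta$ as in Theorem~\ref{thm:cores}.

The union of the boundaries of two distinct intersecting $(k+1)$-simplices has more facets than vertices, so a.a.s.\ $X$ contains no such union. Let $X^-$ be obtained from $X$ by deleting one facet from each boundary of a $(k+1)$-simplex. Then $X^+$ collapses to $X^-$. By Theorem~\ref{thm:cores} and the previous paragraph, a.a.s.\ $H_k(X^-;\F_\ell)=0$ for all primes $\ell$. The universal coefficient theorem now gives both homological assertions.
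\end{proof}

\paragraph{Proof of the Lower Bound on the Threshold.}
The rest of the argument is deterministic. We enlarge $X^+$ to an acyclic complex, thicken it to a $2k$-manifold, and embed that manifold.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Suppose that $X^+$ has the properties listed in Proposition~\ref{prop:integers}. Since its $(k-1)$-skeleton is complete, $X^+$ is $(k-2)$-connected. By the Hurewicz theorem and simplicial approximation, a basis of $H_{k-1}(X^+;\Z)$ is represented by simplicial maps from $(k-1)$-spheres. Attach the simplicial mapping cones of these maps. The result is a simplicial complex $P\supseteq X^+$ that is acyclic over $\Z$, and simply connected if $k\geq3$. Its only faces of dimension greater than $k$ are the disjoint $(k+1)$-simplices of $X^+$. In particular, $P$ collapses to a $k$-complex $P^-$.

Map the vertices $v$ of $P$ to distinct points $(t_v,t_v^2,\dots,t_v^{2k})$ on the moment curve, so that the vertices of each $(k+1)$-simplex are consecutive. Let $g\colon P\to\R^{2k}$ be the linear extension. We claim that $g$ is injective on the union of any two faces with a common vertex.

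If both faces have dimension at most $k$, they have at most $2k+1$ vertices together, and these are affinely independent. If one of them is a $(k+1)$-simplex $\Sigma$, consider the polynomial $\prod_{v\in\Sigma}(t-t_v)$, with one factor repeated if $k$ is odd. Its degree is even and at most $2k$. It thus defines an affine function on $\R^{2k}$ that vanishes at the vertices of $\Sigma$ and is positive at all other vertices. Hence $g^{-1}(g(\Sigma))=\Sigma$. As $g$ is injective on each face, the claim follows. In particular, $g$ is locally injective.

Fix a metric on $P$. By compactness, there are $\delta,\epsilon>0$ such that
\[
\dist(x,x')\leq2\delta\ \text{ and }\ |g(x)-g(x')|<2\epsilon\quad\Longrightarrow\quad\dist(x,x')<\delta.
\]
For each $x\in P$ take a copy of the open $\epsilon$-ball around $g(x)$, and glue the balls of $x$ and $x'$ along their intersection whenever $\dist(x,x')<\delta$. The displayed implication shows that this identification is transitive. We obtain a PL $2k$-manifold in which $P$ is PL embedded.

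Let $Q$ be a regular neighborhood of $P$ in this manifold; we refer to \cite{RS} for the PL topology used here. Then $Q$ is compact and acyclic, so $\partial Q$ is a homology sphere by Poincar\'e--Lefschetz duality. Since $P$ collapses to $P^-$, the manifold $Q$ is also a regular neighborhood of $P^-$, and $Q\setminus P^-$ deformation retracts to $\partial Q$. As $P^-$ has codimension $k$, general position shows that $\pi_1(\partial Q)\to\pi_1(Q)$ is surjective, and is an isomorphism if $k\geq3$.

If $k\geq3$, then $Q$ is a contractible PL manifold of dimension at least $6$ with simply connected boundary. By the $h$-cobordism theorem it is a PL ball, which gives a PL embedding of $X$ in $\R^{2k}$.

If $k=2$, we use two theorems of Freedman \cite{Freedman}: every integral homology $3$-sphere bounds a compact contractible topological $4$-manifold, and every closed $4$-manifold homotopy equivalent to $S^4$ is homeomorphic to $S^4$. Glue a contractible manifold to $Q$ along $\partial Q$. The result is a homology $4$-sphere, and it is simply connected because $\pi_1(\partial Q)\to\pi_1(Q)$ is surjective. So it is homeomorphic to $S^4$. The complex $X$ is a proper subset of it and therefore embeds in $\R^4$.
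\end{proof}

\paragraph{Concluding Remarks.}
For $k\geq3$, Theorems~\ref{thm:upper} and~\ref{thm:lower} show that PL embeddings, topological embeddings and almost embeddings all have the sharp threshold $c_k/n$. For $k=2$ they show this for the last two notions. We do not know whether $X^2(n,c/n)$ has a PL embedding in $\R^4$ for every $c<c_2$.

For $c>c_k$, Theorem~\ref{thm:upper} implies that the smallest value of $\beta_k(M;\F_2)$ for which $X^k(n,c/n)$ embeds in a $2k$-manifold $M$ tends to infinity in probability. We expect it to be of order $n^k$. Our proof loses a factor $2^{\beta_k(M;\F_2)}$ in the pigeonhole step and does not give this.

Finally, one can ask about $\R^{2k-1}$. The link of a vertex in $X^k(n,p)$ is distributed as $X^{k-1}(n-1,p)$, so a.a.s.\ there is no PL embedding in $\R^{2k-1}$ when $c>c_{k-1}$, where $c_1=1$. It is natural to ask whether $c_{k-1}/n$ is the sharp threshold in this case.

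\end{document}
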